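\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}

\begin{document}

\begin{frontmatter}

\title{Non-integrability of the $n$ body problem for every law of force except Hooke's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n\geq 3$ bodies of arbitrary positive masses, in the plane or in space, interacting through an arbitrary analytic central force. We prove that the system is Liouville integrable, with first integrals polynomial in the velocities, only if the force is proportional to the distance. Moreover, unless the pair potential is $b/r^2$ plus a polynomial in $r^2$, all such first integrals are polynomials in the energy and the angular momentum.
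\end{abstract}

\end{frontmatter}

\section{Introduction}

Take $n\geq 3$ point masses $m_i>0$ in $\RR^d$, with $d=2$ or $3$. In the frame of the centre of mass, the configuration space is
$$E=\Big\{q\in(\RR^d)^n,\ \sum m_iq_i=0\Big\},\qquad \langle q,q'\rangle=\sum m_i\,q_i\cdot q_i',$$
of dimension $N=d(n-1)$. For a pair of bodies $e=ij$, write $q_e=q_i-q_j$ and $s_e=q_e\cdot q_e$. With $v=\dot q$, the Hamiltonian is
$$H=T+V,\qquad T=\tfrac12\langle v,v\rangle,\qquad V=\sum_e\kappa_e\,\varphi(s_e).$$
The $\kappa_e$ are non-zero real constants. The \emph{law} $\varphi$ is any real analytic function on an open interval $I\subset(0,\infty)$, and we work over any open ball $\Omega\subset E$ on which all the $s_e$ lie in $I$. By an \emph{integral} we mean a first integral which is polynomial in $v$, of any degree, with coefficients analytic on $\Omega$. It is \emph{classical} if it is a polynomial in $H$ and the components of $C=\sum m_i\,q_i\wedge v_i$, and \emph{additional} otherwise. We call $H$ \emph{integrable} if it has $N$ functionally independent integrals in involution.

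Newton solved the problem for a force proportional to the distance (Principia, Book I, Proposition LXIV), and Jacobi found an additional integral for the inverse cube force. For gravitation, Bruns \cite{Br} excluded additional algebraic first integrals (see also \cite{JT}), and Painlev\'e \cite{Pa} those which are algebraic in the velocities. Meromorphic non-integrability of the planar gravitational problem is proved in \cite{Ts,MS,Co2}, and fixed levels of $H$ and $C$ are studied in \cite{MPC}. Three bodies with some other inverse power laws are treated in \cite{MP}. These works concern other classes of first integrals than ours, but in each of them the law is homogeneous and given in advance. To our knowledge, the question of which laws make the problem integrable has remained open. We prove the following.

\begin{thm}\label{thmA}
Let $\kappa_{ij}=m_im_j$. Then $H$ is integrable if and only if $\varphi(s)=as+c$, that is, if and only if the force is proportional to the distance.
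\end{thm}

\begin{thm}\label{thmB}
Let the $\kappa_e\neq0$ be arbitrary. If $s\varphi(s)$ is not a polynomial, then every integral of $H$ is classical.
\end{thm}

Theorem \ref{thmB} covers, for all $n$ and all masses, the logarithmic, Lennard-Jones, Morse, Yukawa, Gaussian, Plummer and Manev potentials.

The difficulty is that $\varphi$ is unknown and may be transcendental, so there is no explicit variational equation whose Galois group could be computed. As Combot \cite{Co1} does for the Riemann ellipsoid, we work on a covering on which the potential is single valued. He iterates a deck transformation $\sigma$ of such a covering, and obtains a simpler equation as a limit under $\sigma^l$, $l\to\infty$. Integrability imposes an algebraic identity on the monodromy; the identity survives in the limit equation, where it is seen to be false. Here an analogous identity is that $\sigma$ acts unipotently on integrals. We expand the flow along a fixed loop at high energy, and the limit flow contains a rotation, which is not unipotent. The steps are as follows.
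\begin{itemize}
\item An additional integral forces $\varphi$ to satisfy a linear differential equation. This provides a covering $\mathcal M$ on which $H$ and its integrals are holomorphic.
\item Straight lines are the orbits of infinite energy. From their first two variational equations we compute the limit flows attached to the singularities of $\varphi$.
\item These flows exclude all laws but some finite sums of powers. A second limit reduces such a sum to a single power, and this gives Theorem \ref{thmB}.
\item The same flows, and the Morales-Ramis Theorem for polynomial laws, give Theorem \ref{thmA}.
\end{itemize}
Several other ingredients are classical. The expansion of an integral in powers of the velocities goes back to Bruns and Painlev\'e. The linear condition which it imposes on the potential is standard in the direct method \cite{Hi}. Periods of a perturbation along complex loops were used as obstructions by Kozlov \cite{Ko} and Ziglin \cite{Zi}.

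\section{The phase manifold}

Functions are complex valued, scalar products are extended bilinearly to complex vectors, and $\NN$ contains $0$. Gradients refer to $\langle\,,\rangle$. We put
$$X_fg=\{f,g\}=\langle\nabla_vf,\nabla_qg\rangle-\langle\nabla_qf,\nabla_vg\rangle,\qquad\text{so that}\quad [X_f,X_g]=X_{\{f,g\}}.$$
If $F^{[k]}$ denotes the part of degree $k$ in $v$ of $F$, then $F$ is an integral exactly when
\begin{equation}\label{eqrec}
X_TF^{[k]}=\langle\nabla V,\nabla_vF^{[k+2]}\rangle\qquad\text{for all }k.
\end{equation}
In particular the even and odd parts in $v$ of an integral are integrals.

\begin{defi}
The \emph{leading term} of an integral $F$ of degree $D$ is $F^{[D]}$. We write $\mathcal S_D$ for the vector space formed by $0$ and the leading terms of degree $D$.
\end{defi}

The functions $T$ and the components of $C$ are algebraically independent, so classical integrals have their leading terms in $\CC[T,C]$. If $F$ is an additional integral of minimal degree $D$, with leading term $f$, then
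\begin{equation}\label{eqmin}
f\notin\CC[T,C],\qquad \mathcal S_k\subset\CC[T,C]\quad\text{for }k<D.
\end{equation}
Indeed, if $f$ were in $\CC[T,C]$, subtracting a classical integral would lower the degree.

\begin{prop}\label{propfin}
\begin{enumerate}
\item[(a)] Every $f\in\mathcal S_D$ satisfies $X_Tf=0$, and is a polynomial in $(q,v)$ of degree at most $D$ in $q$.
\item[(b)] A germ of integral can be continued along every complex path along which $V$ can be continued. If $V$ is a polynomial, so are the integrals.
\item[(c)] The germs at $q^*$ of integrals of degree at most $D$ form a space of finite dimension $\delta_D(V)$. If holomorphic potentials $V_l$ converge uniformly to $V_\infty$ on a complex ball centred at $q^*$, then $\delta_D(V_\infty)\geq\limsup\delta_D(V_l)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be homogeneous of degree $k$ in $v$, with $X_Tf=0$ over a ball. The function $f(x,y-x)=f(y,y-x)$ is a polynomial of degree at most $k$ in $y$ for fixed $x$, and in $x$ for fixed $y$. By interpolation it is a polynomial of total degree at most $2k$. So $f$ is a polynomial of degree at most $k$ in $q$, which gives (a).

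It follows that $X_T$ is injective on polynomials of bidegree $(k+1,k)$ in $(q,v)$. Apply a left inverse to the Taylor expansion of \eqref{eqrec} at an arbitrary point. We find that the $q$-derivatives of order $k+1$ of the coefficients of $F^{[k]}$ are fixed linear combinations of the derivatives of order $k$ of the coefficients of the right-hand side. Descending induction on $k$ gives (b).

The same induction shows that $F$ is determined by the $D$-jet of its coefficients at $q^*$, and that these coefficients are bounded on smaller balls in terms of this jet and of $\sup|V|$. For (c), extract a subsequence along which the spaces of jets converge in a Grassmannian. By Montel's Theorem, every jet in the limit space is the jet of an integral of $T+V_\infty$.
\end{proof}

For each pair $e$ we introduce the following first integrals of the free motion:
$$R_e=v_e\cdot v_e,\qquad \Delta_e=s_eR_e-(q_e\cdot v_e)^2,\qquad u_e=\Delta_e/R_e.$$
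They also commute with $C$. A germ of holomorphic function $\chi(R_e,\Delta_e)$ is called \emph{non-degenerate} if neither of its partial derivatives $\chi_R,\chi_\Delta$ vanishes identically.

\begin{lem}\label{lemrot}
Let $f$ be a polynomial with $X_Tf=0$, and let $\chi=\chi(R_e,\Delta_e)$ be a germ.
\begin{enumerate}
\item[(a)] If $X_\chi^jf=0$ for some $j$, then $\chi_\Delta\{\Delta_e,f\}=0$.
\item[(b)] If $X_\chi f\in\CC[T,C]$, then $\chi_\Delta\{\Delta_e,f\}=\chi_R\{R_e,f\}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $e=ij$ put $\mu=1/m_i+1/m_j$. We use as coordinates $x=q_e$, $\xi=v_e$, and the orthogonal projections $y,\eta$ of $q,v$ on the subspace $\{q_e=0\}$. Then $X_{R_e}=2\mu\,\xi\cdot\partial_x$. Where $\Delta_e\neq0$, the field $X_{\Delta_e}$ rotates $x$ and $\xi$ in their plane with angular velocity $\omega=2\mu\sqrt{\Delta_e}$. These two flows commute and preserve $R_e,\Delta_e$. So at such a point we have a finite sum
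$$f\circ\exp(tX_{R_e}+\theta X_{\Delta_e})=\sum_{k\in\mathbb Z}p_k(t)e^{ik\omega\theta},$$
where the $p_k$ are polynomials. The flow of $\chi$ at time $\lambda$ corresponds to $(t,\theta)=(\chi_R\lambda,\chi_\Delta\lambda)$. Under the hypothesis of (a), the sum is then a polynomial in $\lambda$. Where $\chi_\Delta\neq0$ this forces $p_k(0)=0$ for $k\neq0$, and so $X_{\Delta_e}f=0$.

In (b), put $X_\chi f=G(T,C)$. Then $X_\chi^2f=0$, so (a) applies and $\chi_RX_{R_e}f=G(T,C)$. This identity is polynomial in $\eta$, so we may set $\eta=0$. There $X_{R_e}f=2\mu X_Tf=0$, while $T=\xi\cdot\xi/(2\mu)$ and $C=x\wedge\xi/\mu$ are still independent. Hence $G=0$.
\end{proof}

The next statement is an analogue of the description of collision invariants in kinetic theory.

\begin{prop}\label{propinv}
A polynomial $f$ which commutes with $R_e$ and $\Delta_e$ for all $e$ belongs to $\CC[T,C]$.
\end{prop}

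\begin{proof}
We may assume that $f$ is real. It also commutes with
$$\{R_{ij},\Delta_{jk}\}=-\frac4{m_j}(q_{jk}\wedge v_{jk})\cdot(v_{ij}\wedge v_{jk}).$$
Let $(\delta q,\delta v)$ be the value of $X_f$ at a generic real point. It annihilates all these functions. First, $v_e\cdot\delta v_e=0$ for all $e$. A complete framework in general position is infinitesimally rigid, so $\delta v=\omega v$ with $\omega\in\mathfrak{so}(d)$. After subtracting $(\omega q,\omega v)$, we have $\delta v=0$.

Now $\delta q_{jk}\wedge v_{jk}$ is orthogonal to $q_{jk}\wedge v_{jk}$ and to $v_{ij}\wedge v_{jk}$. These span $\RR^d\wedge v_{jk}$, because $d\leq3$. Thus $\delta q_e=\lambda_ev_e$ for all $e$. Summing around a triangle shows that its three $\lambda_e$ are equal, so $\delta q=\lambda v$. We have proved that $df$ is a linear combination of $dT$ and $dC$ at generic points.

If the complex vectors $v_i$ span at least a plane, no non-zero $\omega\in\mathfrak{so}(d,\CC)$ annihilates $v$. So the linear map $q\mapsto C(q,v)$ is onto, and has a rational right inverse which is regular at $v$. As $f$ is constant on the fibres of this map, $f=\sum f_\beta(v)C^\beta$, where the $f_\beta$ are rational and regular at all such $v$. Each $df_\beta$ is a multiple of $dT$. So $f_\beta$ is constant on spheres, and is a rational function of $T$. It has no pole, since every complex level of $T$ contains a $v$ of the above kind.
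\end{proof}

\begin{prop}\label{propode}
Assume that $H$ has an additional integral. Then there is a finite set $S\ni0$ such that $\varphi$ can be continued along all paths in $\CC\setminus S$. Its determinations span a space of finite dimension, and have moderate growth in sectors at $0$ and at $\infty$.
\end{prop}

\begin{proof}
Take $f$ as in \eqref{eqmin}, and write $f=\sum f_j$ with $f_j$ homogeneous of degree $j$ in $q$. Then $X_Tf_j=0$. After subtracting classical integrals, no non-zero $f_j$ lies in $\CC[T,C]$.

Use orthonormal coordinates on $E$. For an antisymmetric matrix $\Lambda$ and $G=\sum G_\beta(q)v^\beta$, put $G^\Lambda=\sum(\Lambda\nabla)^\beta G_\beta$. Since $\langle\Lambda\nabla,\nabla\rangle=0$, we have $(X_Tg)^\Lambda=0$ for every $g$. So \eqref{eqrec} gives
$$\sum_j\mathcal L_jV=0,\qquad \mathcal L_jV=\langle\nabla V,\nabla_vf_j\rangle^\Lambda.$$
The operator $\mathcal L_j$ has polynomial coefficients and order at most $D$, and it shifts degrees of homogeneity by $j-D$. Its symbol of order $D$ is $p_j(q,\zeta)=\langle\zeta,\nabla_vf_j(q,\Lambda\zeta)\rangle$.

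Let $h$ be the largest index with $f_h\neq0$. By Proposition \ref{propinv}, and Lemma \ref{lemrot}(b) with $\chi=u_e$, there is a pair $e$ with $\{u_e,f_h\}\not\equiv0$. This bracket is constant along free orbits. A generic free orbit meets the set $\{q_e\cdot v_e=0\}$, on which $du_e=ds_e$. Hence $\langle\nabla s_e,\nabla_vf_h\rangle\neq0$ at some real point where $v\perp\nabla s_e$. We choose $\Lambda$ with $\Lambda\nabla s_e=v$ at this point. Then $p_h(q,\nabla s_e)\not\equiv0$.

We now eliminate the other pairs, as in Abel's method for functional equations. For $e'\neq e$ choose $w\in E$ with $w_{e'}=0$ and $w_e\neq0$. A high power of $\partial_w$ annihilates all the $\mathcal L_j[\varphi(s_{e'})]$, while $\partial_ws_e\not\equiv0$. Applying the product of these powers, we obtain an equation of some order $K$,
$$\sum_j\sum_{k\leq K}c_{jk}(q)\,\varphi^{(k)}(s_e)=0,$$
where $c_{jk}$ is a homogeneous polynomial of degree $j-K+2k$, and $c_{hK}\not\equiv0$. Restrict it to a generic ray $q=\sqrt s\,q_0$ which meets $\Omega$, with $s_e(q_0)=1$:
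$$\sum_{k\leq K}\Big(\sum_jc_{jk}(q_0)s^{j/2}\Big)s^k\varphi^{(k)}(s)=0.$$
This equation holds on all of $I$ by analyticity, and its coefficients are polynomials in $\sqrt s$. This gives the continuation and the finite dimension. As $c_{hK}(q_0)\neq0$, the Fuchs condition holds at $\infty$. The same argument with the smallest index $h$ gives a second equation, which satisfies the Fuchs condition at $0$.
\end{proof}

\begin{defi}
Suppose that $\varphi$ satisfies the conclusion of Proposition \ref{propode}. Let $\mathcal Q$ be the universal covering of $\{q\in E\otimes\CC,\ s_e\notin S\text{ for all }e\}$. The \emph{phase manifold} is $\mathcal M=\mathcal Q\times(E\otimes\CC)$.
\end{defi}

By Proposition \ref{propfin}, $H$ and all its integrals are holomorphic on $\mathcal M$. Leading terms are polynomials, so they are the same on all sheets.

\section{Variational equations}

In this section $\varphi$ satisfies the conclusion of Proposition \ref{propode}.

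\subsection{The limit equation}

After rescaling the velocities, motion at high energy is governed by $T+\epsilon V$ with $\epsilon$ small. For $\epsilon=0$ the orbits are the lines $q+tv$. In the variables $(q-tv,v)$, the vector field becomes $\epsilon X_{V_t}$, where $V_t(q,v)=V(q+tv)$. Fix a point of $\mathcal M$, and a path $\gamma$ in complex time along which its line lifts to $\mathcal M$. The flow along $\gamma$ is holomorphic near this point and near $\epsilon=0$. Composition with it is the operator
\begin{equation}\label{eqtheta}
\Theta_\gamma=1+\epsilon\int_\gamma X_{V_t}\,dt+\epsilon^2\iint_{t'<t}X_{V_{t'}}X_{V_t}\,dt'dt+O(\epsilon^3),
\end{equation}
where $t'<t$ refers to the order along $\gamma$. The successive terms solve the variational equations with respect to $\epsilon$. For $\gamma$ followed by $\gamma'$, we have $\Theta_{\gamma\gamma'}=\Theta_\gamma\Theta_{\gamma'}$.

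\begin{defi}
A germ $\chi$ is a \emph{limit Hamiltonian} of order $k\geq1$ if there is a loop $\gamma$ based at $t=0$, along which $V$ returns to its initial determination, such that $\Theta_\gamma=1+\epsilon^kX_\chi+O(\epsilon^{k+1})$.
\end{defi}

Such a loop defines a deck transformation $\sigma$ of $\mathcal M$ which preserves $H$. The flow of $\chi$ at time $\lambda$ is the limit of the flow along $\gamma^l$, when $l\to\infty$ and $l\epsilon^k\to\lambda$. By \eqref{eqtheta}, for any loop along which $V$ returns to itself, the function
\begin{equation}\label{eqchi}
\chi_1=\oint_\gamma V_t\,dt,\qquad\text{and, if }\chi_1=0,\qquad \chi_2=\frac12\oint_\gamma\{P_t,V_t\}\,dt
\end{equation}
are limit Hamiltonians. Here $P_t$ is any primitive of $V_t$ along $\gamma$.

Since $\sigma$ fixes leading terms, $(\sigma-1)^{D+1}=0$ on the integrals of degree at most $D$. This identity passes to the limit.

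\begin{lem}\label{lemlimit}
If $\chi$ is a limit Hamiltonian of order $k$, then $X_\chi\mathcal S_D\subset\mathcal S_{D-2k}$, where $\mathcal S_j=0$ for $j<0$. In particular $X_\chi^{D+1}\mathcal S_D=0$.
\end{lem}

\begin{proof}
Let $f$ be the leading term of an integral $F$ of degree $D$, which we take with the parity of $D$. By \eqref{eqrec}, $F_\epsilon=\sum_j\epsilon^jF^{[D-2j]}$ is an integral of $T+\epsilon V$. For small $\epsilon$ the orbit followed along $\gamma$ stays near the line. So the continuation of $F$ along it is $\sigma F$, and $\Theta_\gamma(\sigma F)_\epsilon=F_\epsilon$. The integral $G=F-\sigma F$ of $H$ therefore satisfies
$$\sum_j\epsilon^jG^{[D-2j]}=\epsilon^kX_\chi f+O(\epsilon^{k+1}).$$
Thus $G$ has degree at most $D-2k$, and $G^{[D-2k]}=X_\chi f$.
\end{proof}

\begin{prop}\label{propcrit}
If for every pair $e$ there is a non-degenerate limit Hamiltonian $\chi(R_e,\Delta_e)$, then all integrals are classical.
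\end{prop}

\begin{proof}
Otherwise take $f$ as in \eqref{eqmin}. Lemma \ref{lemlimit} gives $X_\chi f\in\CC[T,C]$. By Lemma \ref{lemrot}(b), $f$ commutes with all $R_e$ and $\Delta_e$. This contradicts Proposition \ref{propinv}.
\end{proof}

\subsection{Lines near a singularity}

Fix $s_0\in S$ and a determination of $\varphi$ near $s_0$, and put $z=s-s_0$. The local monodromy acts on a space of finite dimension, so there is a unique expansion
\begin{equation}\label{eqexp}
\varphi=\sum_{\alpha,j}c_{\alpha j}\,z^\alpha(\log z)^j.
\end{equation}
Here $j$ is bounded, and $\alpha$ runs through finitely many classes modulo $\mathbb Z$. The series converges locally uniformly for small $z\neq0$. Essential singularities are allowed.

This determination can be reached by any given pair $e$. Indeed, in the coordinates $(x,y)$ of Lemma \ref{lemrot}, start from a real point $(x^*,y^*)$, and multiply $x^*$ by a varying complex scalar so that $s_e$ follows a prescribed path towards $s_0$. At the same time move $y$ to a generic position. Then, at the limit point $q^1$, we have $s_{e'}\notin S$ for all $e'\neq e$. We stop at a point $q$ close to $q^1$, and perturb the path slightly so that it lifts to $\mathcal Q$. The terms of $V$ with $e'\neq e$ are holomorphic on a ball around $q^1$.

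Choose $v$ with $v_e$ real, non-zero and orthogonal to $x^*$. On the line $q+tv$, and on nearby lines, we put
$$\rho=\sqrt{R_e},\qquad u=u_e,\qquad w=u-s_0,\qquad \tau=(q_e+tv_e)\cdot v_e/\rho.$$
Then $w$ is small and non-zero, and along the line
$$s_e=u+\tau^2,\qquad z=w+\tau^2,\qquad d\tau=\rho\,dt.$$

\begin{lem}\label{lemfirst}
For every pair $e$, the function $\kappa_e\rho^{-1}A$ is a limit Hamiltonian, where
$$A=\sum_{\alpha,j}c_{\alpha j}\,\partial_\alpha^j\big(M(\alpha)w^{\alpha+1/2}\big),\qquad M(\alpha)=\frac{M_0\,e^{i\pi\alpha}}{\Gamma(-\alpha)\Gamma(\alpha+3/2)},\quad M_0\neq0.$$
It is degenerate only if $A$ is constant or is a multiple of $u^{-1/2}$.
\end{lem}

\begin{proof}
Let $\gamma$ be the lemniscate $|\tau^2+w|=|w|$, with the first lobe described positively and the second negatively. Along it $z$ goes from $w$ to $we^{2\pi i}$ and back, so $V$ returns to itself. The other pairs do not contribute to $\chi_1$, and the two lobes contribute equally. Thus $\chi_1=\kappa_e\rho^{-1}A$ with
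$$A=w^{1/2}\int_0^{2\pi}\varphi(s_0+we^{i\theta})\,\frac{ie^{i\theta}\,d\theta}{\sqrt{e^{i\theta}-1}}.$$
For $\varphi=z^\alpha$ this equals $w^{\alpha+1/2}\int_0^\pi e^{i(2\alpha+3/2)x}(\sin x)^{-1/2}dx$, up to a non-zero constant. Cauchy's formula
$$\int_0^\pi e^{iax}(\sin x)^{\nu-1}dx=\frac{2^{1-\nu}\pi\,\Gamma(\nu)\,e^{i\pi a/2}}{\Gamma\left(\frac{\nu+1+a}2\right)\Gamma\left(\frac{\nu+1-a}2\right)}$$
gives $M(\alpha)$. Logarithms are obtained by differentiating in $\alpha$. Finally, the partial derivatives of $R^{-1/2}A(\Delta/R)$ are $R^{-3/2}A'(u)$ and $-R^{-3/2}(A/2+uA')$.
\end{proof}

The zeros of $M$ are simple, and they form the set $\NN\cup(-3/2-\NN)$. To detect the half-integer exponents we need the second variational equation.

\begin{lem}\label{lemsecond}
Assume that $\varphi=h(z)+\psi$ and $\psi=z^{-1/2}g(z)$, with $h$ holomorphic on a disc and $g$ on the punctured disc. Let $\sum_{j\geq0}b_jz^{-j-1}$ be the principal part of $s\psi^2$. Then, for every pair $e$, a non-zero constant multiple of $\rho^{-3}B$ is a limit Hamiltonian, where
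$$B=\sum_{j\geq0}\binom{-3/2}{j}b_j\,(-w)^{-3/2-j}.$$
It is degenerate only if $B$ is constant or is a multiple of $u^{-3/2}$.
\end{lem}

\begin{proof}
Let $\gamma$ turn twice on a small circle around one root of $\tau^2+w$. Call a function \emph{odd} if it changes sign after one turn. An odd function has zero integral over $\gamma$, and has a unique odd primitive. Now $V_t$ is the sum of a holomorphic function and of the odd function $\kappa_e\psi$. So $\chi_1=0$, and we split $P_t$ in the same way. In $\chi_2$, the bracket of the holomorphic parts is holomorphic, and the mixed brackets are odd. Hence $\chi_2=\frac12\kappa_e^2\oint\{Q,\psi\}\,dt$, where $Q$ is the odd primitive of $\psi\,dt$.

A direct computation gives
$$\{s_e(t'),s_e(t)\}=4\mu\rho^{-1}(\tau'-\tau)(u+\tau\tau').$$
Let $\Psi_k$ be the odd primitive of $\tau^k\psi'(s)\,d\tau$, so that $\Psi_1=\psi/2$. Integrating by parts on the double circle, we get
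\begin{align*}
\oint\{Q,\psi\}\,dt&=4\mu\rho^{-3}\oint\big(u\Psi_1\,d\Psi_0-u\Psi_0\,d\Psi_1+\Psi_2\,d\Psi_1-\Psi_1\,d\Psi_2\big)\\
&=4\mu\rho^{-3}\oint\psi\psi'\,(u-\tau^2)\,d\tau=\mu\rho^{-3}\oint s\psi^2\,\frac{d\tau}{\tau^2}.
\end{align*}
As $\tau^{-2}d\tau=\frac12(z-w)^{-3/2}dz$, the residue at $z=0$ gives $2\pi i\mu\rho^{-3}B$. The last assertion follows as in Lemma \ref{lemfirst}.
\end{proof}

\subsection{Loops around infinity}

For the gravitational law, $A$ is constant and $B=0$. In this case we need loops which involve two pairs.

\begin{lem}\label{lemkepler}
Let $\varphi=s^{-1/2}$. Near a generic point, put $\rho_e=\sqrt{R_e}$, $k_e=\kappa_e/\rho_e$, $Y_e=X_{k_e}$ and $L_e=k_e\log\Delta_e$. Up to non-zero constant factors, the functions
$$\sum_e\iota_ek_e\quad(\iota_e=\pm1)\qquad\text{and}\qquad W_{ee'}=Y_eL_{e'}+Y_{e'}L_e\quad(e\neq e')$$
are limit Hamiltonians.
\end{lem}

\begin{proof}
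The roots of the quadratic polynomials $s_e(t)$ are all distinct, so the signs of the distances $r_e=\sqrt{s_e(t)}$ can be changed independently. For each choice of signs $\iota$, take a path $\beta$ from $0$ to a large $t_1>0$, arriving on the sheet where $r_e\sim\iota_e\rho_et$. Let $\gamma_\iota$ be $\beta$, followed by the circle $|t|=t_1$, followed by $\beta^{-1}$. On this sheet $V_t=t^{-1}\sum\iota_ek_e+O(t^{-2})$ is a Laurent series. So $\chi_1=2\pi i\sum\iota_ek_e$, which is the first assertion.

Put $Y_\iota=\sum\iota_eY_e$. By \eqref{eqtheta}, the operator of the circle is $\exp(2\pi i\epsilon Y_\iota)+\epsilon^2O(1/t_1)$ modulo $\epsilon^3$. The operator $\Theta_{\gamma_\iota}$ is its conjugate by $\Theta_\beta$, and does not change when $\beta$ is prolonged along the real axis. With $P_\iota=\int_\beta V_t\,dt$, we therefore have
$$\Theta_{\gamma_\iota}=\exp(2\pi i\epsilon Y_\iota+\epsilon^2X_{Z_\iota})\bmod\epsilon^3,\qquad Z_\iota=-2\pi i\lim_{t_1\to\infty}Y_\iota P_\iota.$$
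A primitive of $\kappa_e/r_e$ is $k_e\log(\rho_er_e+v_e\cdot q_e(t))$. The argument of this logarithm is asymptotic to $2R_et$ if $\iota_e=1$, and to $-\Delta_e/(2R_et)$ if $\iota_e=-1$. Thus
$$P_\iota=-\tfrac12\sum\iota_eL_e+U+(\text{a function of }v\text{ and }t_1)+O(1/t_1),$$
where $U$ does not depend on $\iota$ or $t_1$. The fields $Y_e$ commute and annihilate functions of $v$. So
$$Z_\iota=\pi i\sum_{e,e'}\iota_e\iota_{e'}Y_eL_{e'}-2\pi i\sum_e\iota_eY_eU.$$
Now fix $e\neq e'$, and take the product over all $\iota$ of the loops $\gamma_\iota^{\iota_e\iota_{e'}}$. Modulo $\epsilon^3$ the exponents add, since the $Y_\iota$ commute. By orthogonality of the characters of the group of signs, all that remains is $2^{n(n-1)/2}\pi i\,\epsilon^2X_{W_{ee'}}$.
\end{proof}

\section{Non-integrability}

We begin with the powers which will appear as limits of other laws. The case $\alpha=-1/2$ is a form of the theorem of Bruns and Painlev\'e; we include a proof valid in our setting.

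\begin{lem}\label{lempower}
If $\varphi=s^\alpha$ with $\alpha\in-1/2-\NN$, then all integrals are classical.
\end{lem}

\begin{proof}
If $\alpha\leq-3/2$, apply Lemma \ref{lemsecond} at $s_0=0$. Then $B$ is a non-zero multiple of $u^{2\alpha+1/2}$, and $2\alpha+1/2\leq-5/2$. So Proposition \ref{propcrit} applies.

Let $\alpha=-1/2$, and suppose that $f$ satisfies \eqref{eqmin}. By Lemmas \ref{lemlimit} and \ref{lemkepler}, $Y_ef$ and $\{W_{ee'},f\}$ lie in $\CC[T,C]$. By Lemma \ref{lemrot}(b), $f$ commutes with all the $R_e$. Since $Y_e$ annihilates $f$, $T$ and $C$, it follows that $f$ commutes with $Y_eW_{ee'}$ and $Y_e^2W_{ee'}$. As $Y_eL_e=0$, this means that $f$ commutes with $Y_e^2\log\Delta_{e'}$ and $Y_e^3\log\Delta_{e'}$.

Take $e=ij$ and $e'=jk$. The flow of $Y_e$ translates $q_{jk}$ with velocity $\kappa_ev_{ij}/(m_j\rho_e^3)$. So
$$\Delta_{e'}\circ\exp(\lambda Y_e)=\Delta_{e'}\,(1-\lambda\tau_1)(1-\lambda\tau_2),\qquad \Delta_{e'}\tau_1\tau_2=\frac{\kappa_e^2\,|v_{ij}\wedge v_{jk}|^2}{m_j^2R_e^3}.$$
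The last expression is a non-zero function of $R_{ij},R_{jk},R_{ik}$, so it commutes with $f$. For $p\geq1$ we have $Y_e^p\log\Delta_{e'}=-(p-1)!\,(\tau_1^p+\tau_2^p)$. So $f$ commutes with $\tau_1^2+\tau_2^2$ and $\tau_1^3+\tau_2^3$, and hence with $\tau_1\tau_2$, which is algebraic over them. Thus $f$ commutes with $\Delta_{e'}$, for every $e'$. This contradicts Proposition \ref{propinv}.
\end{proof}

\begin{lem}\label{lemsum}
If $H$ has an additional integral, then $\varphi$ is a finite sum $\sum c_\alpha s^\alpha$. The exponents all lie in $\NN\cup(-1/2-\NN)$, or they all lie in $\NN\cup\{-1\}\cup(-3/2-\NN)$.
\end{lem}

\begin{proof}
Proposition \ref{propode} applies. The functions $A$ and $B$ do not depend on the pair $e$. So, by Proposition \ref{propcrit}, the limit Hamiltonians of Lemmas \ref{lemfirst} and \ref{lemsecond} are degenerate, for every $s_0\in S$ and every determination of $\varphi$.

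Let $s_0\neq0$. Then $A$ is constant or a multiple of $(s_0+w)^{-1/2}$, so it is holomorphic at $w=0$. In the expansion of $A$, the coefficient of $w^{\alpha+1/2}$ is a polynomial in $\log w$. It has the same degree as the coefficient of $z^\alpha$ in \eqref{eqexp} if $M(\alpha)\neq0$, and the degree drops by exactly one if $M(\alpha)=0$. Hence \eqref{eqexp} contains no logarithm, and its exponents lie in $\NN\cup(1/2+\mathbb Z)$. So $\varphi=h+z^{-1/2}g$, as in Lemma \ref{lemsecond}.

Now $B$ is constant or a multiple of $(s_0+w)^{-3/2}$, and it changes sign when $w$ turns around $0$. So $B=0$, and $g^2/z$ has no principal part. This means that $g$ is holomorphic and $g(0)=0$. Then $A$ vanishes at $w=0$, which in view of its form forces $A=0$. Since $M$ has no zero in $1/2+\NN$, we get $g=0$.

Thus no determination of $\varphi$ is singular at a point $s_0\neq0$, and $\varphi$ is holomorphic on the universal covering of $\CC^*$. Its expansion \eqref{eqexp} at $s_0=0$ is then valid everywhere. It is finite, because all determinations have moderate growth at $0$ and $\infty$. At $s_0=0$ we have $w=u$, and $A$ is constant or a multiple of $w^{-1/2}$. The same comparison of coefficients excludes logarithms and gives the two lists of exponents.
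\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume that $H$ has an additional integral of degree $D$, and that $s\varphi(s)$ is not a polynomial. By Lemma \ref{lemsum}, the smallest exponent $\alpha$ of $\varphi$ lies in $-1/2-\NN$. On a small complex ball around $q^*\in\Omega$, we have uniformly
$$c_\alpha^{-1}\,l^{2\alpha}\,V(q/l)\longrightarrow V_\infty=\sum\kappa_es_e^\alpha\qquad(l\to\infty).$$
The number $\delta_D$ is unchanged by continuation along the ray through $q^*$, by a dilation of $q$, and by multiplication of the potential by a non-zero constant. So Proposition \ref{propfin}(c) gives $\delta_D(V_\infty)\geq\delta_D(V)$. The classical integrals of degree at most $D$ form spaces of the same dimension for both potentials. Hence $T+V_\infty$ has an additional integral, contrary to Lemma \ref{lempower}.
\end{proof}

For the remaining laws we need two more tools. The first is a version of Ziglin's Lemma \cite{Zi}.

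\begin{lem}\label{lemzig}
If $H$ is integrable, there are $N$ algebraically independent leading terms in involution. If moreover $V$ is a polynomial of even degree $k>0$, with part of top degree $V_k$, then $T+V_k$ is integrable, with polynomial integrals.
\end{lem}

\begin{proof}
Consider the algebra generated by $N$ independent commuting integrals. Its elements of degree at most $p$ in $v$ form a space of dimension at least $cp^N$, with $c>0$. The leading terms of its elements span a Poisson commutative algebra $\mathcal B$. By Proposition \ref{propfin}(a), $\mathcal B$ contains at least $cp^N$ linearly independent polynomials of total degree at most $2p$.

Let $r$ be the transcendence degree of $\mathcal B$. On a generic affine subspace of dimension $r$, a transcendence basis remains algebraically independent. Restriction to this subspace is injective on $\mathcal B$, because each non-zero element divides a non-zero polynomial in the basis. Hence $cp^N=O(p^r)$, and $r\geq N$.

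If $V$ is a polynomial, so are the integrals. We repeat the argument with the weighted degree in which $q$ has weight $1$ and $v$ has weight $k/2$. The parts of top weight of the integrals commute with that of $H$, which is $T+V_k$.
\end{proof}

\begin{thm}[Morales-Ramis \cite{MR}, case of even degree]\label{thmMR}
Let $W$ be a homogeneous polynomial of even degree $k\geq4$, such that $T+W$ is Liouville integrable with meromorphic first integrals. If $\nabla W(q)=q\neq0$, then every eigenvalue of $\nabla^2W(q)$ is, for some $p\in\mathbb Z$, of one of the forms
$$p+\frac k2p(p-1),\qquad \frac{k-1}{2k}+\frac k2p(p+1),\qquad -\frac18+\frac29(1+3p)^2,$$
the last one being allowed only for $k=4$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $m=\sum m_i$. If $\varphi=as+c$, then $V=am\langle q,q\rangle$ up to a constant, and $H$ is integrable. Conversely, assume that $H$ is integrable. There are only $1+d(d-1)/2<N$ independent classical integrals. So by Theorem \ref{thmB}, $\varphi=b/s+P(s)$ with $P$ a polynomial.

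Suppose that $b\neq0$. Lemma \ref{lemfirst} at $s_0=0$ gives a limit Hamiltonian which is a non-zero multiple of $\Delta_e^{-1/2}$. By Lemmas \ref{lemlimit} and \ref{lemrot}(a), all leading terms commute with all the $\Delta_e$. By Lemma \ref{lemzig}, the fields $X_{\Delta_e}$ are then tangent to a Lagrangian foliation, so $\{\Delta_{12},\Delta_{13}\}=0$. But a half turn of the flow of $\Delta_{12}$ reflects the positions and velocities of bodies $1$ and $2$ through those of their centre of mass, and fixes the other bodies. Take $\Delta_{12}\neq0$, and give body $3$ the position and velocity of body $1$. Then $\Delta_{13}$ vanishes before the half turn and not after it. This contradiction shows that $b=0$.

Suppose now that $k=2\deg P\geq4$. By Lemma \ref{lemzig}, the potential $W=\frac1k\sum m_im_j|q_{ij}|^k$ is integrable. Take $q_1=\dots=q_{n-1}$, with $x=q_1-q_n$ real and $m|x|^{k-2}=1$. Then $\nabla W(q)=q$. The variation $(m_2\zeta,-m_1\zeta,0,\dots,0)$ is an eigenvector of $\nabla^2W(q)$. Its eigenvalue is $\nu=m_n/m$ if $\zeta\perp x$, and $(k-1)\nu$ if $\zeta$ is parallel to $x$.

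These two eigenvalues lie in the interval $(0,k-1)$, and their ratio is $k-1$. For $k\geq6$, the only values in this interval allowed by Theorem \ref{thmMR} are $(k-1)/(2k)$ and $1$, and their ratio is less than $3$. For $k=4$ they are $\frac7{72},\frac{27}{72},\frac{55}{72},\frac{72}{72}$, and no two of them have ratio $3$. So $\deg P\leq1$.
\end{proof}

\begin{rem}\label{remex}
Some exceptions in Theorem \ref{thmB} are necessary. Let $\kappa_{ij}=m_im_j$. For $\varphi=as+b/s+c$, there is Jacobi's integral
$$\langle q,q\rangle\Big(\langle v,v\rangle+2b\sum\kappa_e/s_e\Big)-\langle q,v\rangle^2.$$
So, among the laws on $(0,\infty)$ with $\varphi(s)=o(s^2)$ at infinity, these are exactly the ones with an additional integral. For three equal masses and $\varphi=s^2$, the potential is invariant under the rotations which mix the two normalized Jacobi vectors $x,y$. Then $x\cdot\dot y-y\cdot\dot x$ is an additional integral.
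\end{rem}

\section{Conclusion}

In the plane and in space, the case solved by Newton is the only integrable one, whatever the masses and the analytic law of force. Among non-zero forces which vanish at infinity, only the inverse cube force has even one additional integral. Passing to a covering, as in \cite{Co1}, is thus possible for a potential which is not known in advance, because the supposed integral itself supplies the covering.

Two questions are not settled here. When $\varphi=b/s+P(s)$ with $\deg P\geq2$, we have proved non-integrability, but we have not listed the cases with an additional integral; Remark \ref{remex} shows that there is at least one. We have also treated only first integrals which are polynomial in the velocities. This hypothesis produces the differential equation for $\varphi$, and a wider class of first integrals would need another source of analytic continuation.

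\end{document}
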